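# A Pythagorean inequality for the strength of dependence between random vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp inequality that determines how strongly random vectors can depend on each other. Let $\mathsf w(X)$ be the maximal covariance of $X$ with a standard Gaussian vector. Then $\mathsf w(X,Y)^2\ge \mathsf w(X)^2+\mathsf w(Y)^2$ for all square-integrable random vectors of any dimensions. For non-degenerate vectors, equality holds exactly when $Y$ is a similarity transform of $X$. This identifies the couplings of maximal Wasserstein dependence whenever the marginals agree up to similarity, a problem previously solved only for real-valued components. We also obtain a sharp bound on the functional dependence of a vector response under Gaussian noise. As a further consequence, every Laguerre partition minimizes a weighted Gaussian perimeter, which extends the Gaussian multi-bubble inequality to all Euclidean surface tensions. The key step is that $\mathsf w$ is concave in the underlying Gram matrix.

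## 1 Introduction and main results

A measure of dependence is useful only if its values can be interpreted. For a real-valued response $Y$ and a vector $X$ of predictors, Ansari and Fuchs [3] provide an interpretation through the *conditional convex order*. They write $(Y,X)\preccurlyeq_{ccx}(Y',X')$ if
$$P(Y\ge q_Y(v)\mid X)\le_{cx}P(Y'\ge q_{Y'}(v)\mid X')\quad\text{for all }v\in(0,1),$$
where $q_Y$ is the quantile function and $\le_{cx}$ the convex order. Chatterjee's rank correlation [9] and Wasserstein correlations [24] increase in this order.

The order reduces a comparison of distributions to a comparison of threshold events. This reduction has recently settled extremal problems. Ansari [2] used $\preccurlyeq_{ccx}$ to prove a conjecture of Catalano and Lavenant [8]: the Fréchet–Hoeffding bounds are the bivariate copulas farthest from independence in quadratic Wasserstein distance. Schrott [20] used Gaussian isoperimetry to treat any number of real-valued components with a Gaussian reference law.

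Both arguments need real-valued components. For random vectors, the following question has remained open, and we answer it positively.

Is there an inequality that

- identifies the strongest possible dependence between random vectors,
- provides an explicit normalization of Wasserstein dependence,
- gives a meaning to intermediate degrees of functional dependence, and
- holds in all dimensions and for all distributions with finite variance?

### 1.1 The extremal problem for random vectors

We write $\gamma_n$ for the standard Gaussian law on $\mathbb R^n$ and for its density, and $\mathcal W_2$ for the quadratic Wasserstein distance. For a coupling $\pi$ of laws $\mu_i$ on $\mathbb R^{n_i}$, $i=1,\dots,k$, put $n=\sum n_i$ and
$$\Delta(\pi):=\mathcal W_2^2(\pi,\gamma_n)-\sum_{i=1}^k\mathcal W_2^2(\mu_i,\gamma_{n_i}).$$
For $k=2$, Mordant and Segers [18] show that $\Delta(\pi)\ge0$, with equality only under independence. They define two dependence coefficients by dividing $\Delta(\pi)$ and $\mathcal W_2^2(\pi,\mu_1\otimes\mu_2)$ by their suprema over all couplings. They compute these suprema over Gaussian couplings of Gaussian marginals and ask whether other couplings give larger values. The problem is difficult because a convex functional has to be maximized; see also [8, Section 4.3].

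### 1.2 The Gaussian width of a random vector

All random vectors whose width is taken are square-integrable. The probability space is enlarged whenever needed.

**Definition 1.1 (Gaussian width).** For a random vector $Y$ in $\mathbb R^n$ and any random vector $X$, let
$$\mathsf w(Y):=\sup_{G\sim\gamma_n}\mathbb E\langle Y,G\rangle,\qquad \mathsf w(Y\mid X):=\int\mathsf w\big(P^{Y\mid X=x}\big)\,dP^X(x),$$
where the supremum is over all couplings of $Y$ and $G$.

The functional $\mathsf w$ goes back to Fernique [11] and is a maximal correlation risk measure in the sense of [19]. Since $\mathcal W_2^2(P^Y,\gamma_n)=\mathbb E|Y|^2+n-2\mathsf w(Y)$, we have, for $(X_1,\dots,X_k)\sim\pi$,
$$\Delta(\pi)=2\Big(\sum_{i=1}^k\mathsf w(X_i)-\mathsf w(X_1,\dots,X_k)\Big).\tag{1.1}$$
Thus strong dependence means small joint width.

We call $X$ and $Y$ *similar* if there is $c>0$ such that $|y-y'|=c|x-x'|$ for all points $(x,y)$ and $(x',y')$ in the support of $(X,Y)$. Equivalently, $Y=cO(X)$ almost surely for an affine isometry $O$ defined on the affine hull of the support of $X$.

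### 1.3 Main results

Our first main result determines both extremes of the joint width.

**Theorem 1.2 (Pythagorean inequality).** For all random vectors $X_1,\dots,X_k$,
$$\sum_{i=1}^k\mathsf w(X_i)^2\ \le\ \mathsf w(X_1,\dots,X_k)^2\ \le\ \Big(\sum_{i=1}^k\mathsf w(X_i)\Big)^2.\tag{1.2}$$
The right inequality is an equality if and only if $X_1,\dots,X_k$ are independent. If all $X_i$ are non-degenerate, the left inequality is an equality if and only if they are pairwise similar.

**Remark 1.3.**

(a) The right inequality and its equality case are known [18]. The content of the theorem is the left one.

(b) For jointly Gaussian vectors, the left inequality reduces to a known inequality for the nuclear norm $\|\cdot\|_*$ of a partitioned matrix [5].

(c) It is essential that the width refers to a law. The analogue for the Gaussian width of a set is false. The union of the unit spheres of $\mathbb R^n\times\{0\}$ and $\{0\}\times\mathbb R^n$ has width $(1+o(1))\sqrt n$, and so do both of its projections.

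The second main result bounds how much a Gaussian observation can reveal about an arbitrary vector response.

**Theorem 1.4 (Gaussian noise).** Let $(Z,X)$ be jointly Gaussian with largest canonical correlation $\rho$. Let $Y$ be conditionally independent of $X$ given $Z$. Then
$$\mathsf w(Y\mid X)\ \ge\ \sqrt{1-\rho^2}\;\mathsf w(Y).\tag{1.3}$$
For every law of $Y$ and every $\rho\in[0,1]$, equality is attained by some such model.

**Remark 1.5.**

(a) For real-valued $Y$, (1.3) follows from Borell's inequality [6]. If $Y$ has a continuous distribution function, that inequality says that $(Y,X)$ is $\preccurlyeq_{ccx}$-dominated by a bivariate normal vector with correlation $\rho$.

(b) The direct extension of Borell's inequality to three or more classes of unequal sizes is false [12]. Theorem 1.4 exhibits a functional for which the natural candidates are optimal for all class sizes.

Letting $\rho\to1$ gives our third main result. For distinct $v_1,\dots,v_q\in\mathbb R^m$ and $\psi\in\mathbb R^q$, the associated *Laguerre partition* consists of the sets on which the functions $\langle v_i,x\rangle-\psi_i$ attain their maximum over $i$. Any positive Gaussian masses with sum one arise for a suitable $\psi$.

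**Theorem 1.6 (Isoperimetry).**

(i) If $u:\mathbb R^m\to\mathbb R^n$ is Lipschitz and $C^1$, and $G\sim\gamma_m$, then $\mathsf w(u(G))\le\mathbb E\|Du(G)\|_*$.

(ii) Let $v_1,\dots,v_q\in\mathbb R^m$ be distinct. Among all partitions $(A_1,\dots,A_q)$ of $\mathbb R^m$ into sets of locally finite perimeter with prescribed positive Gaussian masses, the Laguerre partition minimizes
$$\sum_{i<j}|v_i-v_j|\int_{\partial^*A_i\cap\partial^*A_j}\gamma_m\,d\mathcal H^{m-1}.\tag{1.4}$$
The minimum is the width of the law with mass $\gamma_m(A_i)$ at $v_i$.

**Remark 1.7.** If the $v_i$ form a regular simplex, (ii) is the minimality statement in the Gaussian multi-bubble theorem of Milman and Neeman [15]. They also prove uniqueness, which we do not address. Part (ii) allows arbitrary points and any number of cells, and its proof needs no regularity theory for minimizers. The weights $|v_i-v_j|$ appear in [14] for area minimization with prescribed boundary.

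### 1.4 Contribution to the literature and structure of the paper

All three theorems follow from Theorem 2.1, which states that the width is concave in the Gram matrix. To our knowledge, this theorem is new, as are Theorems 1.2 and 1.4 for vectors and Theorem 1.6 for general weights.

The proof uses several earlier ideas.

- Proposition 2.3 is proved by Hörmander's $L^2$ method [13]. Its algebraic step resembles the use of hyperbolic quadratic forms in the Bochner proof of the Alexandrov–Fenchel inequality [21].
- The resulting estimate on Laguerre partitions is a weighted stability inequality. For equal weights, stability of flat Gaussian partitions is due to Milman and Xu [16]. Here we use stability for *all* weights and read it as concavity, which turns a local statement into a global one.
- The Hessian formula in Lemma B.1 has an equal-weights counterpart in [15]. The martingale argument follows [4, 10].
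- To obtain Theorem 1.2 from Theorem 1.4, we couple the second component optimally given the first reference variable, as in [2].

Section 2 states the concavity theorem. Section 3 applies the main results to dependence measures, and Section 4 relates them to the convex order. Appendix A collects standard facts, and Appendix B contains the proofs.

For marginals that are not similar, we obtain a strict upper bound on $\Delta$ but not its exact supremum. We do not study estimation.

## 2 Concavity of the width

For a positive semi-definite $q\times q$ matrix $K$ and a probability vector $p$, let $(Z_1,\dots,Z_q)\sim N(0,K)$ and
$$F_K(\psi):=\mathbb E\max_i(Z_i-\psi_i),\qquad w(K,p):=\inf_{\psi\in\mathbb R^q}\big\{F_K(\psi)+\langle p,\psi\rangle\big\}.$$
If $v_1,\dots,v_q$ have Gram matrix $K$ and the index $J$ has law $p$, then $\mathsf w(v_J)=w(K,p)$ by Kantorovich duality. Concatenating two random vectors adds their Gram matrices.

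**Theorem 2.1 (Concavity).** For every $p$, the function $K\mapsto w(K,p)$ is concave on the cone of positive semi-definite matrices.

**Remark 2.2.**

(a) The infimum over $\psi$ is needed. For example, $t\mapsto\mathbb E(\sqrt t\,G-1)_+$ is not concave near $0$.

(b) If $p$ is uniform and $K$ is invariant under a transitive permutation group, then $\psi=0$ is optimal by convexity and symmetry. Hence the expected maximum of a centered stationary Gaussian process on a finite group is concave in its covariance.

The analytic input is the following estimate. Write $\gamma=\gamma_q$ and $\langle A,B\rangle=\operatorname{tr}(A^\top B)$ for matrices. A *test field* is a smooth, compactly supported map from $\mathbb R^q$ to the antisymmetric $q\times q$ matrices. The adjoint of $\partial_j$ in $L^2(\gamma)$ is $\delta_jf:=x_jf-\partial_jf$. For a matrix field $\Omega$, we set $(\delta\Omega)_i:=\sum_j\delta_j\Omega_{ij}$.

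**Proposition 2.3 (A Hessian-weighted estimate).** Let $\phi:\mathbb R^q\to\mathbb R$ be smooth, with Hessian $H$ satisfying $\epsilon I\le H\le\epsilon^{-1}I$ for some $\epsilon>0$. For every constant matrix $U$ and every test field $\Theta$,
$$\Big(\int\langle HUx,\delta\Theta\rangle\,d\gamma\Big)^2\le\int\langle HU,U\rangle\,d\gamma\int\langle H\delta\Theta,\delta\Theta\rangle\,d\gamma.\tag{2.1}$$

The estimate does not involve $\epsilon$, and each integral is linear in $H$. It therefore extends to the piecewise affine potentials that define $w(K,p)$.

## 3 Dependence measures generated by the width

In this section, all vectors whose width is taken are non-degenerate.

### 3.1 Wasserstein dependence coefficients

**Corollary 3.1 (Couplings of maximal dependence).** Let $(X_1,\dots,X_k)\sim\pi$ have marginals $\mu_i$, and put $\mathsf w_i=\mathsf w(X_i)$.

(i) We have
$$\Delta(\pi)\le2\sum_i\mathsf w_i-2\Big(\sum_i\mathsf w_i^2\Big)^{1/2},$$
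with equality if and only if the $X_i$ are pairwise similar. In particular, if all marginals equal $\mu$, then $\max_\pi\Delta(\pi)=2(k-\sqrt k)\,\mathsf w(\mu)$.

(ii) If $\mu_i=N(0,\Sigma_i)$ with $\Sigma_i$ positive definite, then
$$\mathcal W_2^2(\pi,\mu_1\otimes\dots\otimes\mu_k)\le2\sum_i\operatorname{tr}\Sigma_i-2\Big(\sum_i(\operatorname{tr}\Sigma_i)^2\Big)^{1/2}.$$
If the $\Sigma_i$ have the same size and proportional spectra, this bound and the bound in (i) are attained, and every maximizer is Gaussian.

Part (ii) answers the question in [18] for both coefficients when the spectra are proportional. For arbitrary marginals, Theorem 1.2 suggests the coefficient
$$\mathcal R(X_1,\dots,X_k):=\frac{k-\mathsf w\big(X_1/\mathsf w(X_1),\dots,X_k/\mathsf w(X_k)\big)}{k-\sqrt k},\qquad k\ge2.$$

**Corollary 3.2 (A coefficient for random vectors).** $\mathcal R$ takes values in $[0,1]$. It equals $0$ exactly under independence and $1$ exactly under pairwise similarity. It is invariant under separate similarity transformations of the $X_i$ and continuous with respect to $\mathcal W_2$.

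These are the four properties that Móri and Székely [17] propose as axioms for a dependence measure.

### 3.2 Functional dependence of a vector response

Define
$$\kappa(Y,X):=1-\Big(\frac{\mathsf w(Y\mid X)}{\mathsf w(Y)}\Big)^2.$$

**Theorem 3.3 (Functional dependence).**

(i) $\kappa(Y,X)\in[0,1]$. The value $0$ characterizes independence, and the value $1$ characterizes that $Y$ is a function of $X$.

(ii) $\kappa(Y,X)\le\kappa(Y,(X,X'))$, with equality if and only if $Y$ and $X'$ are conditionally independent given $X$.

(iii) If $Y$ and $Y'$ are real-valued with the same law, then $(Y,X)\preccurlyeq_{ccx}(Y',X')$ implies $\kappa(Y,X)\le\kappa(Y',X')$.

(iv) In the setting of Theorem 1.4, $\kappa(Y,X)\le\rho^2$. The bound is attained for every law of $Y$.

**Remark 3.4.** Parts (i)–(iii) follow from convexity, in the spirit of [3, 7]. Part (iv) calibrates the intermediate values: if $\kappa(Y,X)=r$, then every Gaussian model that generates the pair has squared canonical correlation at least $r$. For jointly normal $(Y,X)$ with $Y$ real, $\kappa$ is the fraction of explained variance, which characterizes $\preccurlyeq_{ccx}$ in that model [3, Theorem 3.1].

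## 4 Comparison with the convex order

Theorem 1.2 has a dual form that bounds a whole Fréchet class by one independent vector.

**Corollary 4.1 (Domination under arbitrary dependence).** Let $G_i\sim\gamma_{n_i}$ be independent, and let $\theta_i\ge0$ satisfy $\sum\theta_i^2\le1$. If $Y_i\le_{cx}\theta_iG_i$ for each $i$, then
$$(Y_1,\dots,Y_k)\le_{cx}(G_1,\dots,G_k),$$
whatever the dependence among the $Y_i$. The condition on the $\theta_i$ cannot be weakened.

Jensen's inequality alone gives this conclusion only under the condition $\sum\theta_i\le1$.

# Appendix

## A Auxiliary results

We use the following standard facts on optimal transport; see [23, Theorems 5.10 and 9.4, Corollary 5.22].

- The supremum defining $\mathsf w(Y)$ is attained. A coupling is optimal if and only if $Y=\nabla\phi(G)$ almost surely for a convex function $\phi$.
- The support of an optimal coupling is monotone: $\langle y-y',g-g'\rangle\ge0$ for any two of its points.
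- Optimal couplings can be chosen measurably in a parameter.

**Lemma A.1 (Basic properties).** Let $Y$ and $Y'$ take values in $\mathbb R^n$.

(i) $\mathsf w(Y\mid X)$ is the maximum of $\mathbb E\langle Y,G\rangle$ over all $G\sim\gamma_n$ independent of $X$. In particular, $\mathsf w(Y\mid X,X')\le\mathsf w(Y\mid X)$.

(ii) $|\mathsf w(Y\mid X)-\mathsf w(Y'\mid X)|\le\sqrt n\,(\mathbb E|Y-Y'|^2)^{1/2}$, and likewise without conditioning.

(iii) $\mathsf w(cO(Y))=c\,\mathsf w(Y)$ for $c\ge0$ and affine isometries $O$. Moreover, $\mathsf w(AG)=\|A\|_*$ for every matrix $A$.

(iv) $\mathsf w(Y)\ge0$, with equality only if $Y$ is degenerate.

*Proof.* Part (i) follows by disintegration and measurable selection. Part (ii) follows from (i) and the Cauchy–Schwarz inequality.

For (iii), the width is positively homogeneous and is unchanged by translations, orthogonal maps and appending zero coordinates. Further, $AG$ has the law of $(AA^\top)^{1/2}G'$ with $G'$ standard Gaussian, and this is the gradient of a convex function of $G'$.

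For (iv), the independent coupling has covariance $0$. If it is optimal, then $Y$ is a function of $G$ and independent of $G$, hence constant. ∎

## B Proofs

### B.1 Proofs of Section 2

**Proof of Proposition 2.3.** Throughout, we use that $\phi_{ijk}=\partial_kH_{ij}$ is symmetric in its three indices.

*Step 1: An identity.* Let $\Omega$ be a test field. The commutation relation between $\partial_j$ and $\delta_l$ gives
$$\partial_j(\delta\Omega)_k=\Omega_{kj}+\sum_l\delta_l\partial_j\Omega_{kl}.$$
Integrating by parts twice, we obtain
$$\begin{aligned}\int\langle H\delta\Omega,\delta\Omega\rangle\,d\gamma&=\int\sum_{i,j,k}\Omega_{ij}H_{ik}\,\partial_j(\delta\Omega)_k\,d\gamma\\&=\int\langle H\Omega,\Omega\rangle\,d\gamma+\int R\,d\gamma,\qquad R:=\sum_{i,j,k,l}H_{ik}\,\partial_l\Omega_{ij}\,\partial_j\Omega_{kl}.\end{aligned}\tag{B.1}$$
No derivative of $H$ remains. The first integration by parts produces $\sum_{i,j}\phi_{ikj}\Omega_{ij}$, and the second produces $\sum_{k,l}\phi_{ikl}\partial_j\Omega_{kl}$. Both vanish by antisymmetry.

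*Step 2: A lower bound for $R$.* Define
$$(\mathcal D\Omega)_{ijl}:=\sum_{\rm cyc}\partial_l(H\Omega+\Omega H)_{ij},\qquad|\mathcal D\Omega|^2:=\sum_{i<j<l}(\mathcal D\Omega)_{ijl}^2,$$
where the cyclic sum runs over the three cyclic permutations of $(i,j,l)$. The terms in which the derivative falls on $H$ are
$$\sum_{\rm cyc}\sum_k(\phi_{kil}\Omega_{kj}-\phi_{kjl}\Omega_{ki})=0.$$

Both $R$ and $|\mathcal D\Omega|^2$ are invariant under orthogonal changes of coordinates. At a given point, we may thus assume $H=\operatorname{diag}(h_1,\dots,h_q)$. Then
$$R=\sum_ih_i\sum_{j,l}\partial_l\Omega_{ij}\,\partial_j\Omega_{il}.$$
Terms with $j=l$ are non-negative, and terms with $j=i$ or $l=i$ vanish.

For a triple $i<j<l$, put $a=\partial_i\Omega_{jl}$, $b=\partial_j\Omega_{li}$ and $c=\partial_l\Omega_{ij}$. This triple contributes $-2Q(a,b,c)$ to $R$, where
$$Q(a,b,c):=h_i\,bc+h_j\,ca+h_l\,ab.$$
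With $\sigma:=h_i+h_j+h_l$ and
$$D:=(\mathcal D\Omega)_{ijl}=(h_j+h_l)a+(h_l+h_i)b+(h_i+h_j)c,$$
we have
$$Q(a-s,b-s,c-s)=\sigma s^2-Ds+Q(a,b,c).$$
The left side is non-positive when $s$ is the median of $a,b,c$. So the quadratic has a real root, which means $Q(a,b,c)\le D^2/(4\sigma)$. Hence $R\ge-|\mathcal D\Omega|^2/(6\epsilon)$, and (B.1) gives
$$\int\langle H\Omega,\Omega\rangle\,d\gamma\le\int\langle H\delta\Omega,\delta\Omega\rangle\,d\gamma+\frac1{6\epsilon}\int|\mathcal D\Omega|^2\,d\gamma.\tag{B.2}$$

*Step 3: Extension.* Inequality (B.2) holds for every antisymmetric $\Omega\in L^2(\gamma)$ whose distributional derivatives $\delta\Omega$ and $\mathcal D\Omega$ lie in $L^2(\gamma)$.

Indeed, $\delta$ and $\mathcal D$ are first-order operators with smooth coefficients and bounded leading coefficients. Multiplying $\Omega$ by cutoffs $\chi(x/r)$, $r\to\infty$, therefore approximates $\Omega$, $\delta\Omega$ and $\mathcal D\Omega$ in $L^2(\gamma)$. For compactly supported $\Omega$, mollification does the same. This is Friedrichs' lemma [13, Lemma 5.2.2]: if $P$ is a first-order operator with smooth coefficients, $\Omega\in L^2$ has compact support and $P\Omega\in L^2$, then $P$ applied to the mollifications of $\Omega$ converges to $P\Omega$ in $L^2$.

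*Step 4: Projection.* Equip the antisymmetric fields in $L^2(\gamma)$ with the inner product
$$(\Omega,\Xi)_H:=\int\langle H\Omega,\Xi\rangle\,d\gamma=\frac12\int\langle H\Omega+\Omega H,\Xi\rangle\,d\gamma.$$
Let $\Omega$ be the orthogonal projection of $\Theta$ onto the closed subspace $\ker\mathcal D$.

Let $u$ be a smooth vector field with bounded first derivatives. The equation
$$(H\Omega_u+\Omega_uH)_{ij}=\partial_iu_j-\partial_ju_i$$
has a bounded antisymmetric solution $\Omega_u$, and $\mathcal D\Omega_u=0$. Thus
$$0=(\Omega_u,\Theta-\Omega)_H=\int\sum_{i,j}\partial_iu_j\,(\Theta-\Omega)_{ij}\,d\gamma.$$
Taking $u$ with compact support shows that $\delta\Omega=\delta\Theta$. Taking $u=U^\top\nabla\phi$, for which $\partial_iu_j=(HU)_{ij}$, gives the second equality in
$$\int\langle HUx,\delta\Theta\rangle\,d\gamma=\int\langle HU,\Theta\rangle\,d\gamma=\int\langle HU,\Omega\rangle\,d\gamma.$$
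The first equality is an integration by parts, in which the derivatives of $H$ vanish as in Step 1. Now (2.1) follows from the Cauchy–Schwarz inequality and (B.2), since $\mathcal D\Omega=0$ and $\delta\Omega=\delta\Theta$. ∎

**Proof of Theorem 2.1.** We may discard indices with $p_i=0$. By Lemma A.1(ii), $w(K,p)$ is continuous in $K$, so it suffices to consider positive definite $K$. The infimum defining $w(K,p)$ is attained at some $\psi$, because the objective is invariant under adding a constant to all $\psi_i$ and is at least $(\min_ip_i)(\max_i\psi_i-\min_i\psi_i)$.

Write $K=VV^\top$, where $V$ is invertible with rows $v_i$. Put $v_{ij}=v_i-v_j$ and
$$\phi(x):=\max_i(\langle v_i,x\rangle-\psi_i).$$
Let $S_{ij}$ be the common face of the Laguerre cells $i$ and $j$. The distributional Hessian of $\phi$ is
$$\sum_{i<j}\frac{v_{ij}v_{ij}^\top}{|v_{ij}|}\,\mathcal H^{q-1}|_{S_{ij}}.$$
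Let $\lambda$ be the finite measure that equals $|v_{ij}|^{-1}\gamma\,\mathcal H^{q-1}$ on $S_{ij}$. For a vector field $a$, let $Ta$ be the function that equals $\langle v_{ij},a\rangle$ on $S_{ij}$, $i<j$. Norms $\|\cdot\|$ below are those of $L^2(\lambda)$. For a symmetric matrix $U$, put
$$e(U):=\sum_{i<j}\lambda(S_{ij})\,|Uv_{ij}|^2.$$

*Step 1: There is $c\in\mathbb R^q$ with*
$$\|T(Ux-c)\|^2\le e(U).\tag{B.3}$$

Apply Proposition 2.3 to a mollification of $\phi$ plus $\eta|x|^2$, and let $\eta$ and the mollification radius tend to zero. The Hessians converge as tempered distributions, so
$$\Big(\int T(Ux)\,T(\delta\Theta)\,d\lambda\Big)^2\le e(U)\,\|T(\delta\Theta)\|^2$$
for all test fields $\Theta$. Let $\mathcal M$ be the closure in $L^2(\lambda)$ of the functions $T(\delta\Theta)$. The last inequality says that the projection of $T(Ux)$ onto $\mathcal M$ has squared norm at most $e(U)$. It remains to show that every $f\in\mathcal M^\perp$ equals $Tc$ for a constant vector $c$.

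For such $f$, consider the locally finite vector measure
$$\nu:=\sum_{i<j}f\,\frac{v_{ij}}{|v_{ij}|}\,\mathcal H^{q-1}|_{S_{ij}}.$$
Since $\gamma\,(\delta\Theta)_k=-\sum_l\partial_l(\gamma\Theta_{kl})$, orthogonality to $\mathcal M$ means that $\partial_l\nu_k=\partial_k\nu_l$ for all $k,l$. Hence $\nu=\nabla h$ for a distribution $h$. As its gradient is a measure, $h$ is a locally integrable function.

The gradient of $h$ vanishes in the interior of each cell, so $h$ equals a constant $c_i'$ on the $i$th cell. Comparing jumps gives $f=c_i'-c_j'$ on $S_{ij}$. Thus $f=Tc$ for $c=V^{-1}c'$, which proves (B.3).

*Step 2: An upper barrier.* Fix a symmetric matrix $\Lambda$. For small $|t|$, put
$$U:=\tfrac12V^{-1}\Lambda V^{-\top},\qquad B_t:=(I+2tU)^{1/2}=I+tU-\tfrac12t^2U^2+O(t^3).$$
For $G\sim\gamma$, we have $VB_tG\sim N(0,K+t\Lambda)$. Consequently, for any $c$, the smooth function
$$\bar w(t):=\mathbb E\,\phi(B_tG-tc)+\langle p,\psi+tVc\rangle$$
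satisfies $\bar w(t)\ge w(K+t\Lambda,p)$, with equality at $t=0$.

For smooth $\phi$ with bounded Hessian $H$, differentiation and Gaussian integration by parts give
$$\frac{d^2}{dt^2}\Big|_{t=0}\mathbb E\,\phi(B_tG-tc)=\int\langle H(Ux-c),Ux-c\rangle\,d\gamma-\int\langle HU,U\rangle\,d\gamma.$$
Both sides are continuous in $\phi$ as a tempered distribution. For the left side, this is seen by differentiating the density of $B_tG-tc$ instead. For our piecewise affine $\phi$, we therefore obtain
$$\bar w''(0)=\|T(Ux-c)\|^2-e(U).\tag{B.4}$$
With $c$ from Step 1, this is non-positive.

*Step 3: Conclusion.* Along any segment of positive definite matrices, $w(\cdot,p)$ is continuous and is touched from above at every interior point by a smooth function with non-positive second derivative there. Such a function is concave. Otherwise, subtracting a suitable affine function and $\eta t^2$, with small $\eta>0$, would produce an interior local minimum. The barrier at that point would have second derivative at least $2\eta$. ∎

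### B.2 Proof of Theorem 1.4

The proof uses the following consequence of Theorem 2.1.

**Lemma B.1.** Let $K$ be positive definite. Then $W(p):=w(K,p)$ is smooth on the open probability simplex. Let $f$ be a measurable map from $\mathbb R^m$ to the probability simplex, and let $G\sim\gamma_m$. Assume that $p=\mathbb Ef(G)$ has positive entries, and put $M=\mathbb E[f(G)G^\top]$. Then
$$-\operatorname{tr}\big(M^\top\nabla^2W(p)\,M\big)\le W(p).$$

*Proof.* The columns of $M$ lie in $\mathbf 1^\perp$, the tangent space of the simplex. The function $F_K$ is smooth in $(K,\psi)$. Let $L=\nabla^2F_K(\psi)$ at the minimizer $\psi=\psi(p)$. By (B.4) with $U=0$,
$$\langle Lc',c'\rangle=\sum_{i<j}\lambda(S_{ij})(c_i'-c_j')^2.$$
All faces have positive measure because $V$ is invertible. Hence $L$ is positive definite on $\mathbf 1^\perp$. The implicit function theorem, applied to $\nabla F_K(\psi)=-p$, shows that $w$ is smooth in $(K,p)$ and that $\nabla^2W=-L^{-1}$ on $\mathbf 1^\perp$.

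The heat equation $\partial_KF_K=\frac12\nabla_\psi^2F_K$ and the envelope theorem give $\partial_Kw=L/2$. Since $w(sK,p)=\sqrt s\,w(K,p)$, it follows that $\operatorname{tr}(KL)=W(p)$. By Theorem 2.1, every positive semi-definite $K'$ satisfies
$$w(K',p)\le W(p)+\tfrac12\operatorname{tr}\big((K'-K)L\big)=\tfrac12W(p)+\tfrac12\operatorname{tr}(K'L).\tag{B.5}$$

Let $V'=L^{-1}M$, with rows $v_i'$. Put $K'=V'V'^\top$ and $\tau=\operatorname{tr}(M^\top L^{-1}M)$, so that $\operatorname{tr}(K'L)=\tau$. Given $G$, draw $J$ from $f(G)$. Then $J\sim p$ and
$$w(K',p)\ge\mathbb E\langle v_J',G\rangle=\tau.$$
Now (B.5) yields $\tau\le W(p)$. ∎

**Proof of Theorem 1.4.** The cases $\rho\in\{0,1\}$ are trivial, so let $0<\rho<1$ and $\sigma=\sqrt{1-\rho^2}$.

*Reduction of the model.* We may assume that $Z\sim\gamma_m$ and that $X$ is standard Gaussian. Then $C=\mathbb E[XZ^\top]$ has operator norm $\rho$. Let $N$ and $N'$ be standard Gaussian, independent of each other and of $(Y,Z)$, and put $X_\rho=\rho Z+\sigma N$. Given $(Y,Z)$, the vector
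$$\rho^{-1}CX_\rho+(I-\rho^{-2}CC^\top)^{1/2}N'$$
has the same law as $X$. Lemma A.1(i) thus gives $\mathsf w(Y\mid X)\ge\mathsf w(Y\mid X_\rho)$, and it suffices to treat $X_\rho$.

*Reduction of the response.* By Lemma A.1(ii), we may assume that $Y=v_J$ takes finitely many values, each with positive probability. Replacing $v_i$ by $(v_i,\eta e_i)$ and letting $\eta\to0$ afterwards, we may also assume that the Gram matrix $K$ is positive definite.

*The martingale.* Let $f_i(z)=P(J=i\mid Z=z)$, and let $B$ be a standard Brownian motion in $\mathbb R^m$. For $t<1$, put
$$p_t:=\mathbb E[f(B_1)\mid B_t].$$
This is a continuous martingale in the open simplex, and $\mathsf w(Y)=W(p_0)$. Since $(Z,X_\rho)$ has the law of $(B_1,B_{\rho^2}/\rho)$, we also have $\mathsf w(Y\mid X_\rho)=\mathbb E\,W(p_{\rho^2})$. Moreover,
$$dp_t=\frac{M_t\,dB_t}{\sqrt{1-t}},\qquad M_t=\int f\big(B_t+\sqrt{1-t}\,g\big)\,g^\top\,d\gamma_m(g).$$
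By Itô's formula, the drift of $W(p_t)/\sqrt{1-t}$ is
$$\frac{W(p_t)+\operatorname{tr}\big(M_t^\top\nabla^2W(p_t)M_t\big)}{2(1-t)^{3/2}}.$$
It is non-negative by Lemma B.1, applied to $f(B_t+\sqrt{1-t}\,\cdot)$. The process is bounded on $[0,\rho^2]$, so it is a submartingale there. Hence $\mathbb E\,W(p_{\rho^2})\ge\sigma W(p_0)$, which is (1.3).

*Sharpness.* Let $X$ and $N$ be independent standard Gaussian vectors, and put $Z=\rho X+\sigma N$. Let $Y=\nabla\phi(Z)$, where the convex function $\phi$ is chosen so that $Y$ has the prescribed law. Given $X$, the vector $Y$ is the gradient of a convex function of $N$. Since $\mathbb E[N\mid Z]=\sigma Z$,
$$\mathsf w(Y\mid X)=\mathbb E\langle Y,N\rangle=\sigma\,\mathbb E\langle Y,Z\rangle=\sigma\,\mathsf w(Y).\qquad∎$$

### B.3 Proof of Theorem 1.2

*The right inequality.* If $(G_1,\dots,G_k)$ is optimal for $(X_1,\dots,X_k)$, then $\mathbb E\langle X_i,G_i\rangle\le\mathsf w(X_i)$ for each $i$. Under equality, each $X_i$ is a function of $G_i$, so the $X_i$ are independent. Conversely, for independent $X_i$, the product of the optimal couplings attains the bound.

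*The left inequality.* By induction, it suffices to treat two vectors $X$ and $Y$, which we may assume non-degenerate. Choose $a,b>0$ proportional to $\mathsf w(X),\mathsf w(Y)$ with $a^2+b^2=1$.

Let $Z$ be an optimal Gaussian vector for $X$. Let $N$ be standard Gaussian and independent of $(X,Y,Z)$, and put $G_1=aZ+bN$. By Lemma A.1(i), there is a standard Gaussian $G_2$, independent of $G_1$, with $\mathbb E\langle Y,G_2\rangle=\mathsf w(Y\mid G_1)$. Theorem 1.4 gives
$$\mathsf w(X,Y)\ge\mathbb E\langle X,G_1\rangle+\mathbb E\langle Y,G_2\rangle\ge a\,\mathsf w(X)+b\,\mathsf w(Y)=\sqrt{\mathsf w(X)^2+\mathsf w(Y)^2}.\tag{B.6}$$

*Equality implies similarity.* Suppose that equality holds in (B.6). Then $(G_1,G_2)$ is optimal for $(X,Y)$. Let $(x',y',g_1',g_2')$ be a point in the support of this coupling. By monotonicity,
$$\langle X-x',G_1-g_1'\rangle+\langle Y-y',G_2-g_2'\rangle\ge0\quad\text{almost surely}.\tag{B.7}$$
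Let $(x,y)$ be in the support of $(X,Y)$ with $x\ne x'$. Put $s=|x-x'|$, $t=|y-y'|$ and $e=(x-x')/s$. For $0<\eta<s$, consider the events
$$E_r:=\big\{|(X,Y)-(x,y)|<\eta,\ |G_1+re|\le1\big\}.$$

On $E_r$, inequality (B.7) gives $(t+\eta)|G_2|\ge r(s-\eta)-C_0$, where $C_0$ does not depend on $r$. As $G_1$ and $G_2$ are independent and standard Gaussian,
$$\limsup_{r\to\infty}r^{-2}\log P(E_r)\le-\frac12-\frac12\Big(\frac{s-\eta}{t+\eta}\Big)^2.$$

On the other hand, the event $\{|(X,Y)-(x,y)|<\eta,\ |Z|\le C_1\}$ has positive probability for large $C_1$, and it is independent of $N$. Since $G_1=aZ+bN$,
$$\liminf_{r\to\infty}r^{-2}\log P(E_r)\ge-\frac1{2b^2}=-\frac12-\frac{a^2}{2b^2}.$$

Comparing the two bounds and letting $\eta\to0$, we obtain $b|x-x'|\le a|y-y'|$. The admissible points $(x',y')$ are dense in the support of $(X,Y)$, so this holds for all pairs of points in that support. Exchanging the roles of $X$ and $Y$ gives the reverse inequality. Hence $X$ and $Y$ are similar.

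For $k>2$, equality on the left of (1.2) forces equality for each pair $X_i,X_j$, because
$$\mathsf w(X_1,\dots,X_k)^2\ge\mathsf w(X_i,X_j)^2+\sum_{l\ne i,j}\mathsf w(X_l)^2.$$

*Similarity implies equality.* If $X_i$ is similar to $X_1$ with ratio $c_i$, then $(X_1,\dots,X_k)$ is similar to $X_1$ with ratio $(\sum c_i^2)^{1/2}$. The claim follows from Lemma A.1(iii). ∎

### B.4 Proof of Theorem 1.6

(i) Let $X$ and $N$ be independent with law $\gamma_m$. Put $\rho=\sqrt{1-\sigma^2}$ and $Y=u(\rho X+\sigma N)$. Conditional widths are unchanged by subtracting a function of $X$, so Theorem 1.4 gives
$$\mathsf w(u(G))\le\sigma^{-1}\mathsf w(Y\mid X)=\mathsf w\Big(\frac{u(\rho X+\sigma N)-u(\rho X)}{\sigma}\,\Big|\,X\Big).$$
As $\sigma\to0$, the difference quotient converges to $Du(X)N$ in $L^2$. By Lemma A.1(ii) and (iii), the right side tends to $\mathbb E\|Du(X)\|_*$.

(ii) Assume that (1.4) is finite, and let $u=\sum_iv_i\mathbf 1_{A_i}$. By the structure of Caccioppoli partitions [1, Section 4.4], $Du$ is the measure that equals $(v_i-v_j)\otimes n_{ij}\,\mathcal H^{m-1}$ on $\partial^*A_i\cap\partial^*A_j$, where $n_{ij}$ is a unit normal. Thus (1.4) equals $\int\gamma_m\,d\|Du\|_*$.

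Let $k_s(x,\cdot)$ be the density of $N(e^{-s}x,(1-e^{-2s})I)$, and put $u_s(x)=\int u(y)k_s(x,y)\,dy$. This function is smooth and Lipschitz. Since $k_s(x,\cdot)$ is bounded by a multiple of $\gamma_m$, integration by parts gives
$$Du_s(x)=e^{-s}\int k_s(x,y)\,Du(dy).$$
Using (i) and $\int k_s(x,y)\,d\gamma_m(x)=\gamma_m(y)$, we obtain
$$\mathsf w(u_s(G))\le\int\gamma_m\,d\|Du\|_*.$$
As $s\to0$, we have $u_s\to u$ in $L^2(\gamma_m)$. Hence (1.4) is at least $\mathsf w(u(G))$, which depends only on the $v_i$ and the masses.

For the Laguerre partition, $u=\nabla\phi$ with $\phi$ convex. Then $\mathsf w(u(G))=\mathbb E\langle\nabla\phi(G),G\rangle$, and Gaussian integration by parts shows that this equals (1.4). ∎

### B.5 Proofs of Sections 3 and 4

**Proof of Corollary 3.1.** Part (i) follows from (1.1) and Theorem 1.2.

For (ii), write the product law as that of $(\Sigma_i^{1/2}G_i)_i$. This gives
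$$\mathcal W_2^2(\pi,\mu_1\otimes\dots\otimes\mu_k)=2\sum_i\operatorname{tr}\Sigma_i-2\,\mathsf w\big(\Sigma_1^{1/2}X_1,\dots,\Sigma_k^{1/2}X_k\big).$$
Since $\mathsf w(\Sigma_i^{1/2}X_i)=\operatorname{tr}\Sigma_i$, Theorem 1.2 yields the bound.

If $\Sigma_i=c_iO_i\Sigma_1O_i^\top$ with $O_i$ orthogonal, then $X_i=\sqrt{c_i}\,O_iX_1$ attains both bounds. In every equality case, each $X_i$ is an affine function of $X_1$, so $\pi$ is Gaussian. ∎

**Proof of Corollary 3.2.** Apply Theorem 1.2 to the vectors $X_i/\mathsf w(X_i)$, which have width one. Invariance and continuity follow from Lemma A.1(ii)–(iv). ∎

**Proof of Theorem 3.3.** The inequality in (ii) is Lemma A.1(i), and conditional independence clearly gives equality.

Conversely, suppose that equality holds. Let $G$ be independent of $(X,X')$ and attain $\mathsf w(Y\mid X,X')$. Then $G$ also attains $\mathsf w(Y\mid X)$. For almost every $x$, given $X=x$, the vector $Y$ is therefore a function of $G$, and $G$ is independent of $X'$. This proves (ii).

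Part (i) follows from (ii) with a constant first predictor and from Lemma A.1(iv).

For (iii), let $\Phi$ be the standard normal distribution function. The function $\mathcal I:=\gamma_1\circ\Phi^{-1}$ is concave on $[0,1]$. On the line, the optimal coupling is comonotone, so Hoeffding's covariance formula gives
$$\mathsf w(Y\mid X)=\int_{\mathbb R}\mathbb E\,\mathcal I\big(P(Y\ge y\mid X)\big)\,dy.$$
For equal marginals, $\preccurlyeq_{ccx}$ orders the conditional probabilities in convex order for every $y$ [3, Remark 1.3(a)]. Hence $\mathsf w(Y\mid X)\ge\mathsf w(Y'\mid X')$.

Part (iv) restates Theorem 1.4. ∎

**Proof of Corollary 4.1.** Write $Y=(Y_1,\dots,Y_k)$. By monotone approximation, it suffices to consider a Lipschitz convex function $\phi$. Let $X=(X_1,\dots,X_k)$ be a measurable subgradient of $\phi$ at $Y$.

By Strassen's theorem [22], there is $G_i'\sim\gamma_{n_i}$ with $\mathbb E[\theta_iG_i'\mid Y_i]=Y_i$. We choose it conditionally independent of $X_i$ given $Y_i$. Then $\mathbb E\langle X_i,Y_i\rangle\le\theta_i\mathsf w(X_i)$. The Cauchy–Schwarz inequality and Theorem 1.2 give $\mathbb E\langle X,Y\rangle\le\mathsf w(X)$. If $G$ is an optimal Gaussian vector for $X$, then
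$$\mathbb E\phi(G)\ge\mathbb E\phi(Y)+\mathbb E\langle X,G-Y\rangle\ge\mathbb E\phi(Y).$$

For sharpness, let the first coordinate of each $Y_i$ be $\theta_iZ$, for one standard normal variable $Z$, and let all other coordinates vanish. Testing with the convex function $y\mapsto(\sum_i\theta_iy_{i,1})^2$ forces $\sum\theta_i^2\le1$. ∎

## References

[1] L. Ambrosio, N. Fusco and D. Pallara. *Functions of Bounded Variation and Free Discontinuity Problems.* Oxford University Press, 2000.

[2] J. Ansari. Copulas farthest from independence in quadratic Wasserstein distance. arXiv:2609.23940, 2026.

[3] J. Ansari and S. Fuchs. An ordering for the strength of functional dependence. arXiv:2511.06498, 2025.

[4] F. Barthe and B. Maurey. Some remarks on isoperimetry of Gaussian type. *Ann. Inst. H. Poincaré Probab. Statist.* 36, 2000.

[5] R. Bhatia and F. Kittaneh. Norm inequalities for partitioned operators and an application. *Math. Ann.* 287, 1990.

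[6] C. Borell. Geometric bounds on the Ornstein–Uhlenbeck velocity process. *Z. Wahrsch. Verw. Gebiete* 70, 1985.

[7] E. Borgonovo, A. Figalli, P. Ghosal, E. Plischke and G. Savaré. Convexity and measures of statistical association. *J. R. Stat. Soc. Ser. B*, 2025.

[8] M. Catalano and H. Lavenant. Measures of dependence based on Wasserstein distances. arXiv:2510.06034, 2025.

[9] S. Chatterjee. A new coefficient of correlation. *J. Amer. Statist. Assoc.* 116, 2021.

[10] R. Eldan. A two-sided estimate for the Gaussian noise stability deficit. *Invent. Math.* 201, 2015.

[11] X. Fernique. Caractérisation de processus à trajectoires majorées ou continues. *Séminaire de Probabilités XII*, 1978.

[12] S. Heilman, E. Mossel and J. Neeman. Standard simplices and pluralities are not the most noise stable. *Israel J. Math.* 213, 2016.

[13] L. Hörmander. *An Introduction to Complex Analysis in Several Variables.* Third edition, North-Holland, 1990.

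[14] G. Lawlor and F. Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. *Pacific J. Math.* 166, 1994.

[15] E. Milman and J. Neeman. The Gaussian double-bubble and multi-bubble conjectures. *Ann. of Math.* 195, 2022.

[16] E. Milman and B. Xu. Standard bubbles (and other Möbius-flat partitions) on model spaces are stable. Preprint, 2025.

[17] T. F. Móri and G. J. Székely. Four simple axioms of dependence measures. *Metrika* 82, 2019.

[18] G. Mordant and J. Segers. Measuring dependence between random vectors via optimal transport. *J. Multivariate Anal.* 189, 2022.

[19] L. Rüschendorf. Law invariant convex risk measures for portfolio vectors. *Statist. Decisions* 24, 2006.

[20] S. Schrott. Couplings farthest from the independent Gaussian. arXiv:2609.10467, 2026.

[21] Y. Shenfeld and R. van Handel. Mixed volumes and the Bochner method. *Proc. Amer. Math. Soc.* 147, 2019.

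[22] V. Strassen. The existence of probability measures with given marginals. *Ann. Math. Statist.* 36, 1965.

[23] C. Villani. *Optimal Transport: Old and New.* Springer, 2009.

[24] J. Wiesel. Measuring association with Wasserstein distances. *Bernoulli* 28, 2022.
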